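# The incompactness spectrum of a variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC the three conjectures in Mekler and Shelah's paper *Almost free algebras*. The essentially non-free spectrum of a variety in a countable language is determined by the construction principles $\mathrm{CP}_n$ it satisfies. These principles form a strict hierarchy. The essentially free spectrum is either empty or the class of all successor cardinals. It follows that non-free almost free groups and non-free almost free abelian groups exist in exactly the same cardinalities. The method also answers the question of Eklof and Mekler whether $\mathrm{Inc}'(R)=\mathrm{Inc}(\mathbb Z)$ for every ring $R$ that is not left perfect.

## 1. Introduction

Let $\mathcal V$ be a variety in a countable language. Write $F(X)$ for its free algebra on $X$ and $*$ for the coproduct. In view of Shelah's singular compactness theorem [13], $\lambda$ always denotes a regular uncountable cardinal.

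An algebra $A$ of cardinality $\lambda$ is *almost free* if it is the union of a continuous chain $(A_\alpha)_{\alpha<\lambda}$ of free subalgebras of smaller cardinality. It is *essentially free* if $A*F(X)$ is free for some $X$. Let $\mathrm{ENINC}(\mathcal V)$ be the class of $\lambda$ in which some almost free algebra is not essentially free. Let $\mathrm{EINC}(\mathcal V)$ be the class of $\lambda$ in which some almost free algebra is essentially free but not free.

We recall two definitions from [9]. Call $H$ a *free factor* of $L$ if $L=H*F(X)$ for some $X$.

The variety satisfies $\mathrm{CP}_n$, for $n\ge1$, if there are countably generated free algebras $H\subseteq H'\subseteq L=H'*F(\omega)$ and a basis of $H$, partitioned into $n$ infinite blocks, such that:

- every subset of the basis that meets some block in a finite set generates a free factor of $L$;
- $H$ is not a free factor of $L$.

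A *$\lambda$-system of height $n$* is a tree $S\subseteq{}^{\le n}\lambda$ with cardinals $\lambda_\eta$ and sets $B_\eta$ for $\eta\in S$, where $\lambda_\emptyset=\lambda$ and $B_\emptyset=\emptyset$. A node is a leaf exactly when $\lambda_\eta=\aleph_0$. For every other node:

- $\lambda_\eta$ is regular and $E_\eta=\{\beta:\eta^\frown\beta\in S\}$ is a stationary subset of $\lambda_\eta$;
- $(B_{\eta^\frown\beta})_{\beta\in E_\eta}$ is increasing and continuous, and $\lambda_{\eta^\frown\beta}\le|B_{\eta^\frown\beta}|<\lambda_\eta$.

Let $\mathrm{NPT}_n(\lambda)$ say that, for some such system, there are countable sets $s_\eta\subseteq\bigcup_iB_{\eta\restriction i}$, indexed by the leaves, such that every subfamily of size $<\lambda$ has a transversal (an injective choice function).

### Previous results

Shelah [14] (see also [4, §§VII.3, VII.3A]) proved that the following are equivalent:

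- there is a non-free almost free abelian group of size $\lambda$;
- some family of $\lambda$ countable sets has no transversal, although all smaller subfamilies do;
- $\mathrm{NPT}_n(\lambda)$ holds for some $n$.

These conditions also yield a non-free almost free group of size $\lambda$. The class of such $\lambda$ is denoted $\mathrm{Inc}(\mathbb Z)$. For general varieties, Eklof and Mekler [3] showed that $\mathrm{ENINC}(\mathcal V)\neq\emptyset$ exactly when $\mathrm{CP}_1$ holds. The general existence theorem is the following.

**Fact 1.1** ([9, Theorem 1.1], from [4, VII.3A.13]). *If $\mathcal V$ satisfies $\mathrm{CP}_n$ and $\mathrm{NPT}_n(\lambda)$ holds, then $\lambda\in\mathrm{ENINC}(\mathcal V)$.*

Mekler and Shelah [9] made three conjectures.

1. The converse of Fact 1.1 holds. They showed it consistent, relative to infinitely many supercompact cardinals, that $\aleph_n\in\mathrm{ENINC}(\mathcal V)$ exactly when $\mathrm{CP}_n$ holds.
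2. $\mathrm{CP}_n$ does not imply $\mathrm{CP}_{n+1}$. They proved this for $n=1$.
3. $\mathrm{EINC}(\mathcal V)$ is empty or is the class of successor cardinals. With Spinas [10], they proved the second alternative when $\mathrm{EINC}(\mathcal V)$ contains a cardinal $(\mu^{\aleph_0})^+$.

I know of no later progress on these conjectures. Recent work on the construction principle, such as [7], concerns its model-theoretic consequences.

### New results

**Theorem A.** *For every variety $\mathcal V$ in a countable language, $\lambda\in\mathrm{ENINC}(\mathcal V)$ if and only if, for some $n\ge1$, $\mathcal V$ satisfies $\mathrm{CP}_n$ and $\mathrm{NPT}_n(\lambda)$ holds.*

Thus $\mathrm{ENINC}(\mathcal V)\subseteq\mathrm{Inc}(\mathbb Z)$ for every such $\mathcal V$. Essentially free groups are free by the Nielsen–Schreier theorem, so we obtain the converse of Shelah's result on groups.

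**Corollary B.** *There is a non-free almost free group of cardinality $\lambda$ if and only if there is a non-free almost free abelian group of cardinality $\lambda$.*

Abelianization does not prove this: a non-free almost free group can have free abelianization [2].

For a ring $R$ of any cardinality, let $\mathrm{Inc}'(R)$ be the class of $\lambda$ such that some non-projective left $R$-module is the union of a continuous chain of length $\lambda$ of $<\lambda$-generated free submodules.

**Theorem C.** *For every ring $R$, $\mathrm{Inc}'(R)\subseteq\mathrm{Inc}(\mathbb Z)$.*

The reverse inclusion is known when $R$ is not left perfect [4, §VII.3A]. So equality holds for those rings, which answers Problem A.1 in the appendix of [4].

**Theorem D.** *For every $n\ge1$, some variety in a countable language satisfies $\mathrm{CP}_n$ but not $\mathrm{CP}_{n+1}$.*

**Theorem E.** *For every variety in a countable language, $\mathrm{EINC}(\mathcal V)$ is empty or is the class of all uncountable successor cardinals.*

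Hence the cardinals in which almost free fails to imply free are determined by two invariants: the number $\sup\{n:\mathrm{CP}_n\text{ holds}\}\le\omega$, and whether $\aleph_1\in\mathrm{EINC}(\mathcal V)$. In particular there are only countably many spectra. By Theorem D, there are infinitely many in the model of [9].

To prove Theorems A and C, we grade essential freeness by properties called *$m$-goodness* and study the least $n$ at which goodness fails. Minimality gives a substitute, Lemma 4.1, for the statement that subalgebras of free algebras are free. The grading is modelled on the work of Geschke [5] and Milovich [11] on projective Boolean algebras.

## 2. Split and pure maps

In §§2–5, $\mathcal V$ is a nontrivial variety which either has a countable language or consists of the left modules over a ring. We allow the empty algebra when there are no constants. A *chain* of algebras is a well-ordered direct system. It is *continuous* if it takes colimits at limit stages. If $D=C*F(Y)$, we say that $D$ is *free over* $C$, with *basis* $Y$.

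Fix a countably infinite set $W$ of new generators. Put $\widehat C=C*F(W)$ and $\widehat f=f*\mathrm{id}$. Call $C$ *quasi-free* if $\widehat C\equiv_{\infty\omega}F(\omega)$. A homomorphism $f:C\to D$ is:

- *stably free* if $D*F(X)\cong C*F(Y)$ over $C$, for some $X,Y$;
- *split* if $(\widehat D,f(c))_{c\in C}\equiv_{\infty\omega}(\widehat C,c)_{c\in C}$;
- *pure* if $C,D$ are quasi-free and $(\widehat C,c)\equiv_{\infty\omega}(\widehat D,\widehat f(c))$ for every finite tuple $c$ in $\widehat C$.

The relation $\equiv_{\infty\omega}$ is characterized by back-and-forth systems and is absolute between transitive models of enough set theory [1]. So the last two notions are absolute, as is quasi-freeness. **We may therefore prove statements about them in a generic extension where the language and all the given data are countable.**

For countably generated algebras, $f$ is split exactly when $\widehat D\cong\widehat C$ over $C$, and this is equivalent to stable freeness. For countable quasi-free algebras, $f$ is pure exactly when every finite restriction of $\widehat f$ extends to an isomorphism. Equivalently, $\widehat f$ maps every finite subset of some basis of $\widehat C$ injectively onto part of a basis of $\widehat D$. Split maps and pure maps are injective.

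**Lemma 2.1.**

1. *Stably free maps, and split maps, are closed under pushouts and under composition of finite or continuous chains.*
2. *Pure maps are closed under composition. A split map with quasi-free domain or codomain is pure.*
3. *(Cancellation.) If $g$ and $gf$ are both split, or both pure, then so is $f$.*
4. *The pushout of a pure map along a split map is pure.*

*Proof.* For stably free maps, (1) follows by pushing out or composing the given isomorphisms, using disjoint sets of added generators. For the remaining statements assume everything countable. This gives (1) for split maps.

Composition and cancellation of pure maps follow from the definition. Suppose $f:C\to D$ is split and one of $C,D$ is quasi-free. Then both are. Since $\widehat f$ is split, any finite part of a basis of $\widehat C$ maps to part of a basis of $D*F(W\sqcup W')$, with $W'$ countable. A suitable bijection $W\sqcup W'\to W$ identifies this algebra with $\widehat D$ and fixes the finitely many elements concerned. So $f$ is pure.

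If $g:D\to E$ and $gf$ are split, then $\widehat D\cong\widehat E\cong\widehat C$ over $C$. This proves (3).

For (4), let $C\to C'$ be split. An isomorphism $\widehat{C'}\cong\widehat C$ over $C$ identifies $\widehat{C'}\to D*_C\widehat{C'}$ with $\widehat f$. ∎

**Lemma 2.2.** *Let $h:F(Z\sqcup Y)\to F(Z\sqcup Y')$ be a pure map of countable algebras fixing $Z$, with $Y'$ infinite. For finite $y\subseteq Y$, the set $Z\cup h(y)$ extends to a basis of the codomain by infinitely many further elements.*

*Proof.* Choose finite $z\subseteq Z$ with $h(y)\subseteq F(z\sqcup Y')$. By purity, $z\cup h(y)$ is part of a basis of $F(Z\sqcup Y'\sqcup W)$. A bijection of bases identifies this algebra with $F(z\sqcup Y')$ and fixes $z\cup h(y)$. So $z\cup h(y)$ is part of an infinite basis of $F(z\sqcup Y')$. Adjoin $Z\setminus z$. ∎

**Lemma 2.3.** *Let $(D_\alpha)_{\alpha\le\theta}$ be a continuous chain with pure successor maps, where $\theta>0$.*

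1. *All its maps are pure.*
2. *If $\theta$ is a limit and $D_\theta\to E$ is pure on each $D_\alpha$ with $\alpha<\theta$, then it is pure.*
3. *If $\theta$ is a limit and a map $C\to D_0$ gives split maps $C\to D_\alpha$ for cofinally many $\alpha<\theta$, then $C\to D_\theta$ is split.*

*Proof.* Assume everything countable. Induction and passage to a cofinal sequence reduce us to $\theta=\omega$.

Suppose first that $D_k=F(Z\sqcup Y_k)$ with $Y_k$ infinite and that the maps fix $Z$. Start with any finite $y_0\subseteq Y_0$. By Lemma 2.2 we can choose increasing finite sets $y_k\subseteq D_k$ such that $Z\cup y_k$ is part of a basis of $D_k$. By bookkeeping, we can ensure that each element of $D_\omega$ is generated by some $Z\cup y_k$. Then $Z\cup\bigcup_k y_k$ is a basis of $D_\omega$.

Apply this to the algebras $\widehat{D_k}$, with $Z=\emptyset$. The basis criterion for purity gives (1) and (2). For (3), $C$ is quasi-free. Apply the construction to $\widehat{D_k}*F(\omega)$, with $Z$ a basis of $\widehat C$. ∎

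**Lemma 2.4.** *Given $B\to C\to D\to E$, suppose that $B\to D$ and $C\to E$ are split and $D\to E$ is pure. Then $B\to C$ is split.*

*Proof.* Assume everything countable. The map $u:C\to D$ is pure by cancellation. An isomorphism $\widehat E\cong\widehat C$ over $C$ gives a pure map $v:D\to\widehat C$ such that $vu$ is the canonical inclusion. Alternating $v*\mathrm{id}$ and $u*\mathrm{id}$ gives a chain of pure maps
$$D\to C*F(W_0)\to D*F(W_0)\to C*F(W_0\sqcup W_1)\to\cdots.$$
Its colimit is $C*F(\omega)$ over $C$, and every second term is split over $B$. Apply Lemma 2.3(3) and cancellation. ∎

## 3. Presentations and goodness

We regard a *presentation* as a set whose elements are generators and relations. A *subpresentation* is a subset containing the generators that occur in its relations. Write $[U]$ for the algebra presented by $U$. This construction takes directed unions to colimits, and
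$$[U\cup V]=[U]*_{[U\cap V]}[V].$$
For $U\subseteq V$, write $U\le V$ if $[U]\to[V]$ is split, and $U\preceq V$ if it is pure. Thus $\emptyset\le V$ means that $[V]$ is quasi-free. By Lemma 2.1,
$$U\cap V\le V\quad\Longrightarrow\quad U\le U\cup V.\tag{PO}$$

**Lemma 3.1.** *Suppose $[D]$ is free. There are countable sets $b(p)\subseteq D$, for $p\in D$, with the following property. Call a subpresentation $U$* basic *if $b(p)\subseteq U$ for all $p\in U$. Then $[U]$ is free and $U\le V$ whenever $U\subseteq V$ are basic.*

*Proof.* Let $X$ be a basis of $[D]$. Express each generator of $D$ by a term in $X$, and each member of $X$ by a term in the generators of $D$. For each generator $g$, choose a finite subpresentation proving that the two substitutions in succession return $g$.

Close $\{p\}$ in $D\sqcup X$ under these finite choices and under taking the generators of a relation. Let $b(p)$ be the part of this closure in $D$. For basic $U$, let $X_U$ be the set of members of $X$ reached from $U$. The substitutions give inverse isomorphisms $[U]\cong F(X_U)$, compatible with inclusions. ∎

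Unions and intersections of basic sets are basic.

A *model* will mean an elementary submodel of $H(\chi)$ that contains the language and the set of identities of $\mathcal V$ as elements. Here $\chi$ is a sufficiently large regular cardinal.

**Lemma 3.2.** *If $U\subseteq V$ are presentations belonging to a model $M$, then $U\le V$ if and only if $U\cap M\le V\cap M$.*

*Proof.* If the language is countable, the transitive collapse of $M$ sends $[U]\to[V]$ to a copy of $[U\cap M]\to[V\cap M]$. Use absoluteness.

For modules, let $s,t,u$ range over finite subpresentations of $V$, and put $Q_s=\operatorname{coker}([s\cap U]\to[s])$. We claim that $U\le V$ is equivalent to the conjunction of the following conditions.

1. For every $s$ there is $t$, with $s\cap U\subseteq t\subseteq U$, such that $[s\cap U]\to[t]$ factors through $[s\cap U]\to[s]$.
2. For every $s$ there is $t\supseteq s$ such that $Q_s\to Q_t$ factors through a finitely generated free module.
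3. For every $s$ there is $t\supseteq s$ such that, for every $u\supseteq t$, $Q_s\to Q_t$ factors through $Q_s\to Q_u$.

These conditions are absolute, so assume everything countable. Then $U\le V$ says that $[U]\to[V]$ is injective with projective cokernel. A retraction onto $[U]$ gives (1), and (1) gives injectivity. Conditions (2) and (3) say that the cokernel is flat and Mittag-Leffler. For countably generated modules, this is equivalent to projectivity [12, II.2]. This proves the claim.

The finite subpresentations of $V\cap M$ are exactly those of $V$ that belong to $M$. The lemma follows by elementarity. ∎

A *closure function* on $D$ assigns a countable set $f(u)\subseteq D$ to each finite $u\subseteq D$. A subpresentation $L\subseteq D$ is *$f$-closed* if $f(u)\subseteq L$ for all finite $u\subseteq L$. Intersections and directed unions of $f$-closed sets are $f$-closed. Every infinite set lies in an $f$-closed set of the same size.

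**Definition.** Let $B,D$ be subpresentations of a presentation, and let $m\ge0$. The pair $(B,D)$ is *$m$-good* if there is a closure function $f$ on $D$, called a *witness*, such that for all $f$-closed $L,L_1,\dots,L_k$,
$$(B\cup L_1\cup\dots\cup L_k)\cap L\ \le\ L\quad\text{if }0\le k\le m,$$
$$(B\cup L_1\cup\dots\cup L_k)\cap L\ \preceq\ L\quad\text{if }0\le k\le m+1.$$
We call $D$ *$m$-good* if $(\emptyset,D)$ is.

Enlarging a witness gives a witness. By Lemma 3.1, a presentation of a free algebra is $m$-good for all $m$. If $f$ is a witness as above and $K\subseteq L$ are $f$-closed, then
$$(B,L)\text{ is }m\text{-good, and }(B\cup K,L)\text{ is }(m-1)\text{-good if }m\ge1.\tag{G}$$

**Lemma 3.3.** *If $[D]$ is quasi-free and $B\cap D\le D$, then $(B,D)$ is $0$-good.*

*Proof.* We may assume $B\subseteq D$. Let $f(u)$ be the intersection of $D$ with the Skolem hull of $u\cup\{B,D\}$. Each $f$-closed $L$ equals $D\cap M_L$, where $M_L$ is the hull of $L\cup\{B,D\}$. By Lemma 3.2, $[L]$ is quasi-free and $B\cap L\le L$. It remains to prove $(B\cap L)\cup K\preceq L$ for $f$-closed $K\subseteq L$.

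Suppose first that the language is countable. Consider the following property of a finite tuple $y$ in $\widehat{[D]}$:
$$(\widehat{[D]},y,c)_{c\in[B]}\equiv_{\infty\omega}(\widehat{[B]},w,c)_{c\in[B]},$$
where $w$ is a tuple of distinct members of $W$. For tuples in $M_L$, absoluteness makes this equivalent to the same property for $[B\cap L]\to[L]$. The same holds for $K$.

Now make everything countable. The property then says that $y$ is part of an infinite relative basis. Choose an infinite basis $Y$ of $\widehat{[K]}$ over $[B\cap K]$. By the preceding paragraph, each finite subset of $Y$ is part of an infinite basis of $\widehat{[L]}$ over $[B\cap L]$. Hence the map
$$[(B\cap L)\cup K]*F(W)=[B\cap L]*F(Y)\longrightarrow\widehat{[L]}$$
agrees on every finite set with an isomorphism, as required.

For an uncountable language, compute the algebras attached to $K$ and $L$ using only the symbols and identities in $M_K$ and $M_L$, respectively. This is what the transitive collapses compute, so we obtain the same statements about relative bases. They are witnessed by equational derivations and therefore remain true in $\mathcal V$. ∎

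**Lemma 3.4.** *If $P$ is $m$-good for every $m$, then $[P]$ is essentially free.*

*Proof.* Combine the witnesses into one function $f$. We show by induction on $|L|$ that $[U]\to[L]$ is stably free whenever $L$ is $f$-closed and $U$ is a finite union of $f$-closed subsets of $L$.

For countable $L$ this follows from $U\le L$. Otherwise write $L$ as the union of a continuous chain of smaller $f$-closed sets $L_\xi$. The steps in the chain
$$[U]\to[U\cup L_0]\to[U\cup L_1]\to\cdots$$
are pushouts of $[U\cap L_0]\to[L_0]$ and of $[(U\cup L_\xi)\cap L_{\xi+1}]\to[L_{\xi+1}]$. Apply the induction hypothesis and Lemma 2.1(1). Finally take $U=\emptyset$ and $L=P$. ∎

## 4. Passing from one level of goodness to the next

Fix $n\ge1$, an $(n-1)$-good presentation $P$, and a witness $f_*$. In this section and the next, *closed* means $f_*$-closed. Any closed sets $K\subseteq L$ satisfy $K\preceq L$.

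**Lemma 4.1.** *Let $U=U_0\cup L_1\cup\dots\cup L_k$, where $k\le n-1$ and the $L_i$ are closed. If $N$ is closed and contains the subpresentation $U_0$, then $U\cap N\le U$.*

*Proof.* Adjoin $L_1,\dots,L_k$ to $U\cap N$ one at a time. The set already constructed meets $L_j$ in $(N\cup L_1\cup\dots\cup L_{j-1})\cap L_j$. This is $\le L_j$, since $j\le n-1$. Apply (PO). ∎

For the rest of this section, let $m\ge1$ and let $B$ be a union of at most $n-1$ closed sets. Write $K\sqsubset L$ if $K\subseteq L$ and $(B\cup K,L)$ is $(m-1)$-good.

**Lemma 4.2.** *Let $(D_\alpha)_{\alpha\le\theta}$ be a continuous increasing chain of closed sets. Suppose $f_0$ witnesses that $(B,D_0)$ is $m$-good. Suppose $f_{\alpha+1}$ witnesses both that $(B,D_{\alpha+1})$ is $m$-good and that $D_\alpha\sqsubset D_{\alpha+1}$. Call a closed $L\subseteq D_\theta$* admissible *if $L\cap D_0$ is $f_0$-closed and each $L\cap D_{\alpha+1}$ is either contained in $D_\alpha$ or $f_{\alpha+1}$-closed.*

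*Then $(B,D_\theta)$ is $m$-good, and $L\sqsubset D_\theta$ for every admissible $L$.*

*Proof.* There is a closure function $f$ whose closed sets are all admissible. Indeed, put into $f(u)$ the sets $f_*(u)$ and $f_0(u\cap D_0)$, and all $f_{\alpha+1}(v)$ such that $u$ meets $D_{\alpha+1}\setminus D_\alpha$ and $v\subseteq u\cap D_{\alpha+1}$. Both conclusions therefore follow once we verify the conditions of $m$-goodness for admissible $L,L_1,\dots,L_k$, where $k\le m+1$.

Put
$$E_\alpha=L\cap D_\alpha,\qquad C_\alpha=(B\cup L_1\cup\dots\cup L_k)\cap E_\alpha.$$
Call $L_i$ *active at $\alpha$* if it meets $D_{\alpha+1}\setminus D_\alpha$. Let $k_\alpha$ be the number of indices $i$ for which this holds. When $k_\alpha\le m$, we have:

- (i) $C_{\alpha+1}\cup E_\alpha\preceq E_{\alpha+1}$, and $\le$ holds here if $k_\alpha\le m-1$;
- (ii) $C_\alpha\le C_{\alpha+1}$.

Both are trivial if $E_\alpha=E_{\alpha+1}$. Otherwise $E_{\alpha+1}$ is $f_{\alpha+1}$-closed. Statement (i) then follows from $D_\alpha\sqsubset D_{\alpha+1}$, because $D_\alpha$ absorbs the traces of the inactive sets.

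For (ii), Lemma 4.1 gives $B\cap E_\alpha\le B\cap E_{\alpha+1}$. So $C_\alpha\le C_\alpha\cup(B\cap E_{\alpha+1})$ by (PO). Now adjoin the sets $L_i\cap E_{\alpha+1}$, for active $L_i$, one at a time. Each meets the preceding union in the trace of $B\cup D_\alpha$ and at most $m-1$ active sets. Each step is therefore split, by $D_\alpha\sqsubset D_{\alpha+1}$ and (PO).

We prove by induction that $C_\alpha\preceq E_\alpha$, and that $C_\alpha\le E_\alpha$ if $k\le m$. The case $\alpha=0$ is a hypothesis.

At a successor, assume $E_{\alpha+1}\ne E_\alpha$. If $k_\alpha=k$, use the $m$-goodness of $(B,D_{\alpha+1})$. Otherwise $k_\alpha\le k-1$. The map $[C_{\alpha+1}]\to[C_{\alpha+1}\cup E_\alpha]$ is the pushout of $[C_\alpha]\to[E_\alpha]$ along the split map in (ii). So it is pure, and it is split if $k\le m$. Compose with (i).

At a limit $\gamma$, we have $C_\alpha\preceq E_\alpha\preceq E_\gamma$ for $\alpha<\gamma$. Cancellation and Lemma 2.3(2) give $C_\gamma\preceq E_\gamma$.

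Suppose also that $k\le m$. Then (ii) always applies, so $C_\alpha\le C_\gamma$. Put $Q_\alpha=C_\gamma\cup E_\alpha$. For $\alpha<\gamma$, the induction hypothesis and (PO) give
$$C_\gamma\le Q_\alpha,\qquad C_{\alpha+1}\cup E_\alpha\le Q_\alpha.$$
The map $[Q_\alpha]\to[Q_{\alpha+1}]$ is the pushout of the pure map in (i) along the second of these split maps. Hence $Q_\alpha\preceq Q_{\alpha+1}$. Lemma 2.3(3) gives $C_\gamma\le Q_\gamma=E_\gamma$. ∎

A *filtration* of a set of regular uncountable size $\kappa$ is a continuous increasing $\kappa$-sequence of smaller sets whose union is that set.

**Lemma 4.3.** *Suppose $(B,D)$ is not $m$-good, but $D$ has a filtration by closed sets $D_\beta$ with every $(B,D_\beta)$ $m$-good. After passing to a closed cofinal subsequence, $D_\beta\sqsubset D_{\beta+1}$ fails for stationarily many $\beta$.*

*Proof.* Let $E$ be the set of $\beta$ for which $D_\beta\sqsubset D_\gamma$ fails for some $\gamma>\beta$. By Lemma 4.2, $E$ meets every club. Choose a continuous increasing sequence $(\beta_\xi)$, taking $\beta_{\xi+1}$ to be such a $\gamma$ whenever $\beta_\xi\in E$. We have $\beta_\xi=\xi$ for club many $\xi$. ∎

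The next proof adapts the game proof of singular compactness [13, 6].

**Lemma 4.4.** *Let $D$ be closed and of singular cardinality $\mu$. Let $g$ be a closure function on $D$ that enlarges $f_*$. If $(B,L)$ is $m$-good for every $g$-closed $L$ of size $<\mu$, then $(B,D)$ is $m$-good.*

*Proof.* For infinite $\kappa<\mu$, consider the following game of length $\omega$. In round $k$, player I plays a subset of $D$ of size at most $\kappa$. Player II covers it by a $g$-closed set $L^k$ of size $\kappa$, with $L^{k-1}\sqsubset L^k$ if $k>0$. Player II wins if she can always move. The game is closed, hence determined.

Given a strategy for I, build a continuous chain $(E_\xi)_{\xi<\kappa^+}$ of $g$-closed sets of size $\kappa$. Let $E_0$ contain his first move, and let $E_{\xi+1}$ contain his answers to all finite sequences from $\{E_\zeta:\zeta\le\xi\}$. The union $E$ has size $<\mu$, so $(B,E)$ is $m$-good. Club many $E_\xi$ are closed under a witness. By (G), II defeats the strategy by playing such sets with increasing indices. So II has a winning strategy.

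Let $\nu=\operatorname{cf}\mu$, and let $(\mu_i)_{i<\nu}$ be a continuous increasing sequence of cardinals with $\mu_0\ge\nu$ and supremum $\mu$. Play the games for all $\mu_i$ simultaneously, with II following winning strategies. Enumerate her $k$th move in game $i$ as $L_i^k=\{a^k_{i,\xi}:\xi<\mu_i\}$. Let $f_i^k$ witness both that $(B,L_i^k)$ is $m$-good and, if $k>0$, that $L_i^{k-1}\sqsubset L_i^k$.

Player I's first moves cover $D$. In round $k+1$ of game $i$ he plays the set consisting of:

- all $a^k_{j,\xi}$ with $j<\nu$ and $\xi<\min(\mu_i,\mu_j)$;
- all members of $f^l_{i+1}(u)$, for $l\le k$ and finite $u\subseteq L_i^k\cap L_{i+1}^l$.

Put $L_i=\bigcup_kL_i^k$. By the first clause,
$$L_i=\{a^k_{j,\xi}:k<\omega,\ j<\nu,\ \xi<\min(\mu_i,\mu_j)\}.$$
So the $L_i$ form a continuous increasing chain with union $D$. By the second clause, $L_i$ is admissible for the chain $(L^l_{i+1})_{l<\omega}$. Lemma 4.2 gives $L_i\sqsubset L_{i+1}$. A second application of that lemma finishes the proof. ∎

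## 5. Proof of Theorems A and C

Let $A$ be the union of a continuous chain $(A_\delta)_{\delta<\lambda}$ of $<\lambda$-generated free subalgebras, and suppose $A$ is not essentially free. For modules, essentially free means projective. We find $n$ such that $\mathrm{NPT}_n(\lambda)$ holds and, if the language is countable, $\mathrm{CP}_n$ holds. With Fact 1.1 and Shelah's characterization of $\mathrm{Inc}(\mathbb Z)$, this proves both theorems.

Choose a presentation $P$ of $A$ with a filtration $(P_\delta)_{\delta<\lambda}$ such that $[P_\delta]=A_\delta$. To obtain $P_{\delta+1}$, add a basis of $A_{\delta+1}$ and relations expressing the old generators in that basis. Fix a notion of basic set in each $P_\delta$, as in Lemma 3.1.

Some model containing $P$ meets it in a set $P_\delta$. So $[P]$ is quasi-free by Lemma 3.2, and $P$ is $0$-good by Lemma 3.3. By Lemma 3.4 there is a least $n\ge1$ such that $P$ is not $n$-good. Fix $f_*$ as in §4, with $f_*(\emptyset)$ infinite. Passing to a club, assume every $P_\delta$ is closed.

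### 5.1. The tree

We build a tree whose leaves have length $n$, with closed sets $D_\eta$ and, for $\eta\neq\emptyset$, closed sets $B_\eta$. For $\eta$ of length $j$, put
$$\bar B_\eta=\bigcup_{1\le i\le j}B_{\eta\restriction i},\qquad\lambda_\eta=|D_\eta|.$$
The pair $(\bar B_\eta,D_\eta)$ will fail to be $(n-j)$-good. For $j<n$ we also choose a filtration $(B_{\eta^\frown\beta})_{\beta<\lambda_\eta}$ of $D_\eta$ by closed sets such that
$$E_\eta=\{\beta:(\bar B_\eta\cup B_{\eta^\frown\beta},\,B_{\eta^\frown(\beta+1)})\text{ is not }(n-j-1)\text{-good}\}$$
is stationary. The successors of $\eta$ are the nodes $\eta^\frown\beta$ with $\beta\in E_\eta$.

At the root, take $D_\emptyset=P$ and $B_{\langle\delta\rangle}=P_\delta$, after thinning the filtration by Lemma 4.3. Let $g_\delta$ be a closure function on $P_{\delta+1}$, enlarging $f_*$, whose closed sets meet $P_\delta$ in basic sets.

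Let $\eta=\zeta^\frown\beta$ have length $j\ge1$, with $\beta\in E_\zeta$, and put $\delta=\eta(0)$. Choose a $g_\delta$-closed $D_\eta\subseteq B_{\zeta^\frown(\beta+1)}$ of least cardinality such that $(\bar B_\eta,D_\eta)$ is not $(n-j)$-good.

Suppose $j<n$. Then $\bar B_\eta\cap D_\eta\le D_\eta$. So $D_\eta$ is uncountable, since otherwise the constant function with value $D_\eta$ would witness goodness. By minimality and Lemma 4.4, $\lambda_\eta$ is regular. Lemma 4.3 supplies the required filtration, by $g_\delta$-closed sets.

Suppose $j=n$. By Lemma 3.3, $\bar B_\eta\cap D_\eta\not\le D_\eta$. By Lemma 3.2 and minimality, $D_\eta$ is countable. Put $S^i_\eta=D_\eta\cap B_{\eta\restriction i}$. These are closed sets, and
$$S^1_\eta\cup\dots\cup S^n_\eta\preceq D_\eta,\qquad S^1_\eta\cup\dots\cup S^n_\eta\not\le D_\eta.\tag{1}$$
Since $P$ is $(n-1)$-good, it follows that
$$S^i_\eta\not\subseteq S^{i'}_\eta\quad\text{for }i\ne i'.\tag{2}$$

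Every node $\eta\ne\emptyset$ satisfies $\lambda_\eta\le|B_\eta|$. This is clear for leaves. If it failed at a node of length $j<n$, some $\beta\in E_\eta$ would have $B_\eta\cap D_\eta\subseteq B_{\eta^\frown\beta}$. A leaf $\xi$ extending $\eta^\frown\beta$ would then satisfy $S^j_\xi\subseteq S^{j+1}_\xi$, contrary to (2).

Write $\operatorname{Fin}(X)$ for the set of finite subsets of $X$. Our tree is a $\lambda$-system of height $n$ when equipped with the sets
$$B^*_{\eta^\frown\beta}=\{\eta\}\times\operatorname{Fin}(B_{\eta^\frown\beta})\times\omega.$$

### 5.2. The construction principle

In this subsection the language is countable. Fix a leaf and omit its subscript. For $\emptyset\ne J\subseteq\{1,\dots,n\}$ put
$$S_J=\bigcap_{i\in J}S^i,\qquad\partial S_J=S_J\cap\bigcup_{i\notin J}S^i.$$
By $(n-1)$-goodness, $\partial S_J\le S_J$. So there are pairwise disjoint countably infinite sets $W_J$ of new generators, and infinite sets $Y_J$, with
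$$[S_J]*F(W_J)=[\partial S_J]*F(Y_J).$$

For every upward closed family $\mathcal U$ of such sets $J$, the algebra
$$H_{\mathcal U}=\Big[\bigcup_{J\in\mathcal U}S_J\Big]*F\Big(\bigsqcup_{J\in\mathcal U}W_J\Big)$$
is free on $\bigsqcup_{J\in\mathcal U}Y_J$. This follows by induction on $|\mathcal U|$: if $J$ is minimal in $\mathcal U$, then $S_J$ meets the union of the other sets in $\partial S_J$.

Let $H=F(Y)$ correspond to the family of all $J$. Put $H'=[D]*F(\bigsqcup_JW_J)$, which is free, and $L=H'*F(\omega)$. By (1), $H\to H'$ is pure, hence an embedding, and $H$ is not a free factor of $L$.

Omitting only $J=\{i\}$ gives $H_i=F(Y\setminus Y_{\{i\}})$. Since $\bigcup_{j\ne i}S^j\le D$, the algebra $L$ has an infinite basis over $H_i$. Apply Lemma 2.2 to $H\to L$. It shows that $(Y\setminus Y_{\{i\}})\cup y$ extends to a basis of $L$ for every finite $y\subseteq Y_{\{i\}}$. Partition $Y$ into $n$ blocks, the $i$th containing $Y_{\{i\}}$. This witnesses $\mathrm{CP}_n$.

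### 5.3. A criterion for transversals

A *tower over $p$* is a finite sequence of models $K^1,\dots,K^r$, each containing $p$ and of size $<\chi$, such that $K^a\in K^b$ for $a<b$. The following lemma uses the decomposition underlying Davies trees; compare [11].

**Lemma 5.1.** *Let $(s_\eta)_{\eta\in T}$ be countable sets of the form $s'_\eta\times\omega$, and let $p$ be a parameter coding this family. Suppose that for every tower over $p$ with union $K$, and every $\eta\in T\setminus K$, we have $s_\eta\not\subseteq K$. Then the family has a transversal.*

*Proof.* We show by induction on $|T'|$, for all towers at once, that each $T'\subseteq T\setminus K$ has a transversal avoiding $K$. Each $s_\eta\setminus K$ is nonempty, hence infinite. This settles the countable case.

Otherwise cover $T'$ by a continuous chain of models $N_\xi$ of size $<|T'|$, each having $p$ and the members of the tower as elements. Apply the induction hypothesis to $T'\cap N_0$ with the given tower. Apply it to $T'\cap(N_{\xi+1}\setminus N_\xi)$ with the tower extended by $N_\xi$. Since $\eta\in N_\xi$ implies $s_\eta\subseteq N_\xi$, these transversals have disjoint ranges. ∎

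Fix $\alpha<\lambda$. It suffices in each case below to apply Lemma 5.1 to the leaves with $\eta(0)<\alpha$. The parameter $p$ codes $\alpha$ and all the objects chosen in the construction.

### 5.4. The case $n\ge2$

Every closed $L$ now satisfies $L\le P$. For each leaf put
$$s_\eta=\bigcup_{i=1}^n\{\eta\restriction(i-1)\}\times\operatorname{Fin}(S^i_\eta)\times\omega.$$
Suppose a tower has union $K$, with $\eta\notin K$, $s_\eta\subseteq K$ and $\delta=\eta(0)<\alpha$. We derive a contradiction. Write $S^i=S^i_\eta$.

Exhaust $S^i$ by an increasing sequence of finite sets. Some model $K_i$ in the tower contains infinitely many of the corresponding triples. Thus $\eta\restriction(i-1)\in K_i$ and $S^i\subseteq K_i$. Discard the other models, so that $K=K_1\cup\dots\cup K_n$. List the remaining tower as $K^1,\dots,K^r$.

Let $l<n$ be greatest with $\eta\restriction l\in K_i$. Any element of $D_\eta\setminus B_{\eta\restriction(l+1)}$ enters the filtration of $D_{\eta\restriction l}$ at stage $\eta(l)+1$. It cannot belong to $K_i$, since then $\eta(l)\in K_i$. Hence $S^i\subseteq K_i\cap D_\eta\subseteq S^{l+1}$. By (2), $l+1=i$. Consequently
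$$K_i\cap D_\eta=S^i,\qquad\delta\notin K_1,\qquad\delta\in K_2\cap\dots\cap K_n.\tag{3}$$

*Step 1: $K\cap P_{\delta+1}\le P$.* Put $\rho_{r+1}=\delta+1$. For $a=r,\dots,1$, let $\rho_a$ be the least member of $K^a\cap[\rho_{a+1},\alpha]$. By downward induction, $\rho_a\in K^b$ for every $b\ge a$, because $\rho_a$ is definable from $\rho_{a+1}$ and $K^a$.

So $\rho_1$ belongs to every model of the tower. Therefore $K\cap P_{\rho_1}$ is basic in $P_{\rho_1}$, and $K\cap P_{\rho_1}\le P$.

Since $K^a$ misses $[\rho_{a+1},\rho_a)$, we have $K^a\cap P_{\rho_a}\subseteq P_{\rho_{a+1}}$. Thus $K\cap P_{\rho_a}$ is a union of at most $n$ closed sets, one of which lies in $P_{\rho_{a+1}}$. Lemma 4.1 gives $K\cap P_{\rho_{a+1}}\le K\cap P_{\rho_a}$. Composing these relations proves Step 1.

*Step 2: replace $K_1$ by $S^1$.* Put $L_i=K_i\cap P_{\delta+1}$ and $U=S^1\cup L_2\cup\dots\cup L_n$. Since $\delta\notin K_1$, we have $S^1\subseteq L_1\subseteq P_\delta$.

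The set $U\cap P_\delta$ is basic in $P_\delta$, by the choice of $g_\delta$ and by (3). Applying Lemma 4.1 to it, with $N=L_1$, gives
$$U\cap L_1\le U\cap P_\delta\le P.$$
By cancellation, $U\cap L_1\le L_1$. By (PO) and Step 1,
$$U\le U\cup L_1=K\cap P_{\delta+1}\le P.$$

*Step 3: intersect with $D_\eta$.* Since $S^1\subseteq D_\eta$, Lemma 4.1 gives $U\cap D_\eta\le U\le P$. By cancellation, $U\cap D_\eta\le D_\eta$. But $U\cap D_\eta=S^1\cup\dots\cup S^n$ by (3), contradicting (1).

Thus $\mathrm{NPT}_n(\lambda)$ holds.

### 5.5. The case $n=1$

Here we choose a different stationary set. Let $E$ consist of those $\delta$ for which some countable $S_\delta\le P_\delta$ satisfies $S_\delta\not\le P$.

Suppose a club misses $E$. Take $\delta<\gamma$ in this club, and a countable model $M$ containing $\delta$, $\gamma$ and our data. The sets $P_\delta\cap M$ and $P_\gamma\cap M$ are basic in $P_\delta$ and $P_\gamma$, so both are $\le P$. By cancellation, $P_\delta\cap M\le P_\gamma\cap M$. By Lemmas 3.2 and 3.3, $(P_\delta,P_\gamma)$ is $0$-good. Lemma 4.2 then makes $P$ $1$-good, a contradiction. So $E$ is stationary.

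For $\delta\in E$, Lemma 2.3(3) shows that $S_\delta\not\le P_\gamma$ for all sufficiently large $\gamma$. Passing to a club and reindexing, assume this holds for every $\gamma>\delta$. Use the system with leaves $\langle\delta\rangle$ for $\delta\in E$ and sets $\operatorname{Fin}(P_\delta)\times\omega$. Put $s_\delta=\operatorname{Fin}(S_\delta)\times\omega$.

Suppose $\delta<\alpha$ lies outside the union of a tower that covers $s_\delta$. As before, $S_\delta\subseteq M$ for a single model $M$ in the tower. Let $\gamma=\min(M\cap[\delta,\alpha])$, so $\gamma>\delta$. Then
$$S_\delta\subseteq M\cap P_\gamma\subseteq P_\delta\subseteq P_\gamma.$$
Here $S_\delta\le P_\delta$, $M\cap P_\gamma\le P_\gamma$ and $P_\delta\preceq P_\gamma$. Lemma 2.4 gives $S_\delta\le M\cap P_\gamma\le P_\gamma$, a contradiction.

So $\mathrm{NPT}_1(\lambda)$ holds. This completes the proof of Theorems A and C. ∎

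## 6. Proof of Theorem D

Fix $n\ge1$. We use a many-sorted form of the Jónsson–Tarski pairing operations.

### 6.1. The variety

For a set $I$, an *$I$-structure* consists of:

- sets $A_i$ for $i\in I$, whose elements are *states with head $i$*;
- sets $\Phi_e$ for $e=(e_0,\dots,e_n)\in I^{n+1}$, whose elements are *tokens of colour $e$*;
- bijections $p_{e,r}:A_{e_r}\times\Phi_e\to A_{e_r}$ for all $e$ and $0\le r\le n$.

With the components of the inverse bijections as operations, these form a many-sorted variety. Let $M(I)$ be free on one state $x_i$ of each head $i$. Let $T(I)$ be the disjoint union of its sets of states.

Given $\sigma:J\to T(I)$, let $\nu(j)$ be the head of $\sigma(j)$. Make a $J$-structure $\nu^*M(I)$ from the sets $A_{\nu(j)}$ and $\Phi_{\nu\circ e}$ and the maps $p_{\nu\circ e,r}$. Then $\sigma$ extends uniquely to a homomorphism $M(J)\to\nu^*M(I)$. This gives a substitution map $\sigma^\sharp:T(J)\to T(I)$.

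By uniqueness, $\tau^\sharp\sigma^\sharp=(\tau^\sharp\sigma)^\sharp$, and substituting the generators gives the identity. Each term, and each derivation of an equation, mentions only finitely many indices. Thus the countable sets $T(k)$, for $k<\omega$, form a clone. Its variety $\mathcal V_n$ has a countable language and has $T(I)$ as its free algebra on $I$.

If $\sigma^\sharp$ has an inverse substitution, then the maps on heads are inverse to each other, and so are the many-sorted homomorphisms. Hence **the bases of $T(I)$ are exactly the bases of $M(I)$ that consist of states.**

### 6.2. Which sets extend to bases

A *cell* of $M(I)$ is an instance $s=p_{e,r}(t,\varphi)$, including its label $(e,r)$. Its *head* is $e_r$, and its two *sides* are $\{s\}$ and $\{t,\varphi\}$. An *orientation* designates one side of each cell as its inputs and the other as its outputs, subject to two conditions:

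- no element is an output of two cells;
- the relation "$u$ is an input of a cell having $v$ as an output" is well founded.

The *sources* of an orientation are the elements that are not outputs.

A set is a basis of $M(I)$ exactly when it is the set of sources of an orientation. Indeed, a sort-preserving map on the sources extends uniquely to a homomorphism by well-founded recursion. Conversely, start with any sorted set. At each of $\omega$ stages, for every label and every state or pair lacking a cell with that label, adjoin new elements forming the other side. The result is an $I$-structure with an orientation whose sources are the given set. So it is the free structure on that set.

Fix a basis $X$ with exactly one state of each head, and an orientation with sources $X$. For $Y\subseteq M(I)$, let $R(Y)$ be the least set of cells that contains:

- every cell with an output in $Y$;
- every cell with an output that is an input of a cell in $R(Y)$.

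Thus $R(Y)=\bigcup_{y\in Y}R(\{y\})$.

**Lemma 6.1.** *The set $Y$ is contained in a basis of $M(I)$ if and only if:*

- *(a) no element is an input of two cells of $R(Y)$, and no member of $Y$ is an input of a cell of $R(Y)$;*
- *(b) there is no infinite sequence $c_0,c_1,\dots$ in $R(Y)$ in which an output of each $c_k$ is an input of $c_{k+1}$.*

*In that case one such basis is*
$$Y^*=(X\cup\{\text{outputs of cells of }R(Y)\})\setminus\{\text{inputs of cells of }R(Y)\}.$$

*Proof.* Take an orientation whose sources include $Y$. By induction on the definition of $R(Y)$, it reverses every cell of $R(Y)$. Conditions (a) and (b) follow.

Conversely, assume (a) and (b), and reverse exactly the cells of $R(Y)$. By (a) and the definition of $R(Y)$, no element becomes an output of two cells. A new input of a reversed cell cannot be an output of an unreversed cell. So an infinite descending sequence of cells would either avoid $R(Y)$ or eventually remain in it. The first is impossible, and the second contradicts (b). We have an orientation, and its sources are $Y^*\supseteq Y$. ∎

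Assume (a) and (b). Each cell has one input state and one output state, both with the head of the cell. So the cells of $R(Y)$ with head $i$ form a finite path, possibly empty, beginning at the state of $X$ with head $i$. The path ends at the unique state of $Y^*$ with that head. If $y\in Y$ has head $i$, then $y$ is this end, and the whole path lies in $R(\{y\})$.

Now take $X=\{x_i:i\in I\}$. Call a token *loose for $Y$* if it is an output of a cell of $R(Y)$ and an input of none. These are the tokens in $Y^*$. Write $\operatorname{hd}(Y)$ for the set of heads of the states in $Y$.

**Lemma 6.2.** *A set $Y$ of states extends to a basis of $T(I)$ if and only if it satisfies (a), (b) and:*

- *(c) there is a finite-to-one map that assigns to each loose token an entry of its colour lying outside $\operatorname{hd}(Y)$.*

*Proof.* Assume the three conditions. For each $i$, use the maps $p_{e,r}$ to combine the state of $Y^*$ with head $i$ successively with the finitely many tokens assigned to $i$. These are invertible changes of generators on disjoint finite sets. They produce a basis of states containing $Y$.

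Conversely, let $Y'\supseteq Y$ be a basis of states. Then (a) and (b) hold. Apply Lemma 6.1 to $Y'$, with $Y^*$ in place of $X$, and call the resulting set of cells $R'$. No basis properly contains another, so the basis produced is $Y'$ itself. Thus every token of $Y^*$ is an input of a cell of $R'$. Assign to the token the head $i$ of that cell.

The assignment is finite-to-one, since each cell has one token and the path with head $i$ is finite. That path is nonempty, so the state of $Y^*$ with head $i$ is an input of a cell of $R'$. This state is therefore not in $Y'$, and $i\notin\operatorname{hd}(Y)$. ∎

### 6.3. $\mathcal V_n$ satisfies $\mathrm{CP}_n$

Let $I=\{\infty\}\cup(\{1,\dots,n\}\times\omega)$, $H'=T(I)$ and $L=T(I\sqcup\omega)$. Put $e^m=(\infty,(1,m),\dots,(n,m))$. Define $h_{1,m}$ and $\varphi_m$ by
$$x_{(1,m)}=p_{e^m,1}(h_{1,m},\varphi_m),$$
and put $h_{k,m}=x_{(k,m)}$ for $k\ge2$. Let $Y$ consist of all $h_{k,m}$, with blocks indexed by $k$.

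Every $Y'\subseteq Y$ satisfies (a) and (b). Its loose tokens are the $\varphi_m$ with $h_{1,m}\in Y'$. Suppose $Y'$ meets block $k$ in a finite set. Assign $\varphi_m$ to $(k,m)$ if $h_{k,m}\notin Y'$, and to $\infty$ otherwise. This verifies (c), so $Y'$ extends to a basis of $L$. In particular, $Y$ freely generates a subalgebra $H$.

For $Y$ itself, every $\varphi_m$ would have to be assigned to $\infty$. So $H$ is not a free factor of $L$.

### 6.4. $\mathcal V_n$ does not satisfy $\mathrm{CP}_{n+1}$

Let $Y=Y_0\sqcup\dots\sqcup Y_n\subseteq T(\omega)$. Suppose each finite subset of $Y$, and each $Y\setminus Y_k$, extends to a basis. It suffices to show that $Y$ does too.

Condition (a) has finite character, so it holds. An infinite sequence violating (b) would have infinitely many terms in one $R(Y_k)$. By the definition of $R(Y_k)$ it would lie entirely there, which is impossible. So (b) holds.

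Let $\varphi$ be loose for $Y$, with colour $e$. Suppose every entry of $e$ lies in $\operatorname{hd}(Y)$, and let $u\subseteq Y$ be the finite set of states with those heads. The cell with output $\varphi$ has an entry of $e$ as its head, so it lies in $R(u)$. Then $\varphi$ is loose for $u$, contradicting (c) for $u$.

We may therefore assign to each loose token the largest entry of its colour outside $\operatorname{hd}(Y)$. Suppose this map is not finite-to-one. Then there are a finite $Z\subseteq\omega\setminus\operatorname{hd}(Y)$ and infinitely many loose tokens whose colours have all entries in $Z\cup\operatorname{hd}(Y)$.

Only finitely many cells of $R(Y)$ have heads in $Z$. So infinitely many of these tokens are outputs of cells with heads in $\operatorname{hd}(Y)$. Each of their colours has at most $n$ entries in $\operatorname{hd}(Y)$, and hence misses some $\operatorname{hd}(Y_k)$. Fix a $k$ that works for infinitely many of them.

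Those tokens are loose for $Y\setminus Y_k$. Every entry of their colours outside $\operatorname{hd}(Y\setminus Y_k)$ lies in $Z$. This contradicts (c) for $Y\setminus Y_k$. Hence $Y$ satisfies (c), and Theorem D follows. ∎

## 7. Proof of Theorem E

The language is again countable. For $C\subseteq D$, write $D^{(k)}$ for the coproduct of $k$ copies of $D$ amalgamated over $C$.

Mekler, Shelah and Spinas [10] consider the following property $\mathrm{Pr}_1$: there are countable algebras $C\subseteq D$ such that $C$ is free, $D*F(\omega)$ is free over $C$, and $D^{(\omega)}*F(\omega)$ is not free over $C*F(\omega)$. They prove that $\mathrm{EINC}(\mathcal V)$ consists of successor cardinals [10, §1], and that it contains all uncountable successor cardinals if $\mathrm{Pr}_1$ holds [10, Theorem 2.2].

So assume $\mathrm{Pr}_1$ fails, and let $A$ be essentially free of cardinality $\lambda$. We show that $A$ is free. First note:

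$(\dagger)$ If $C\subseteq D$ is a split inclusion of nonempty countable quasi-free algebras, then $D^{(\omega)}$ is free over $C$.

To see this, apply the failure of $\mathrm{Pr}_1$ to $\widehat C\subseteq\widehat D$, and push out along a retraction $\widehat C*F(\omega)\to C$.

**Saturated sets.** We use a closure argument similar to one in [10]. Write
$$G=A*F(Z)=F(X),\qquad|Z|=|X|=\lambda.$$
Let $\pi:G\to A$ be the retraction sending $Z$ to a fixed $a_0\in A$. Fix a finite support in $X$ for each element of $G$. For each $x\in X$, fix an expression for $x$ as a term in $\pi(X)\cup Z$. Call $U\subseteq X\sqcup Z$ *saturated* if it contains:

- the supports of $a_0$, of each $z\in U\cap Z$, and of $\pi(x)$ for each $x\in U\cap X$;
- the members of $X\sqcup Z$ used in the expression for each $x\in U\cap X$.

Unions and intersections of saturated sets are saturated, and every element lies in a countable one. Put $X_U=X\cap U$, $Z_U=Z\cap U$ and $A_U=\pi(F(X_U))$.

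The set $A_U\cup Z_U$ generates $F(X_U)$. Composing a retraction $G\to F(X_U)$ with $\pi$ shows that $A_U$ is a retract of $A$. Hence $F(X_U)=A_U*F(Z_U)$. For saturated $U\subseteq V$, pushing out along $\pi:F(X_U)\to A_U$ gives
$$A_V*F(Z_V\setminus Z_U)\cong A_U*F(X_V\setminus X_U)\quad\text{over }A_U.\tag{4}$$

**Step 1: we may assume $|X\cap A|=\lambda$.** Let $U$ be saturated and of size $<\lambda$. Choose a countable saturated $V$ with $A_V\not\subseteq A_U$. Put $C=A_{U\cap V}$ and $D=A_V$. By (4) and $(\dagger)$, $D^{(\omega)}$ has a nonempty basis over $C$. A member $b$ of this basis lies in some $D^{(k)}$ with $k$ finite. By cancellation, $C*F(b)\to D^{(k)}$ is split.

Write $b=t(d^1,\dots,d^k)$, where the $d^j$ are the copies of one finite tuple $d$ from $D$. Write $d=s(r,u)$, with $r\subseteq X_{U\cap V}$ and $u\subseteq X_V\setminus U$ finite.

The $k$th amalgamated power of $F(X_V)$ over $F(X_{U\cap V})$ is free on $X_{U\cap V}$ and $k$ copies of $X_V\setminus U$. It is also the coproduct of $D^{(k)}$, $F(Z_{U\cap V})$ and a free algebra. So the map into it from $F(X_{U\cap V})*F(b)$ is split. By cancellation,
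$$F(r)*F(b)\to F(r\sqcup u^1\sqcup\dots\sqcup u^k),\qquad b\mapsto t\big(s(r,u^1),\dots,s(r,u^k)\big)\tag{5}$$
is split. This statement depends only on the terms $s$ and $t$.

Do this for each member $U_\alpha$ of a filtration of $X\sqcup Z$ by saturated sets. By Fodor's lemma and the countability of the language, $\lambda$ many $\alpha$ give the same $r,s,t,k$. Since $u_\alpha\cap U_\alpha=\emptyset$, we may take their tuples $u_\alpha$ pairwise disjoint. Group these indices into $k$-tuples and apply $t$ to the corresponding tuples $d_\alpha\subseteq A$.

By (5), we obtain elements $b_\xi\in A$ and pairwise disjoint finite sets $v_\xi\subseteq X\setminus r$, for $\xi<\lambda$, such that $F(r)*F(b_\xi)\to F(r\sqcup v_\xi)$ is split. We may leave $\lambda$ members of $X$ unused. From these choose disjoint countably infinite sets $T_\xi$. Each $r\cup\{b_\xi\}$ extends to a basis of $F(r\sqcup v_\xi\sqcup T_\xi)$. Amalgamating over $F(r)$ gives a basis of $G$ containing every $b_\xi$. Take this basis as $X$, and redefine the saturated sets accordingly.

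**Step 2: $A$ is free.** Exhaust $X\sqcup Z$ by a continuous chain of saturated sets $U_\xi$. Arrange that $U_0$ and each $U_{\xi+1}\setminus U_\xi$ are countable and contain infinitely many members of both $Z$ and $X\cap A$. It suffices to prove that $E$ is free over $B$ when $(B,E)$ is $(F(\emptyset),A_{U_0})$ or $(A_{U_\xi},A_{U_{\xi+1}})$.

In either case $E$ is countably generated over $B$, and we have an algebra
$$G'=E*F(Z')=B*F(X'),$$
where $Z',X'$ are countably infinite and $X'\cap E$ is infinite. Call a finite set *primitive* if it is part of a countably infinite basis of $G'$ over $B$.

For finite $e\subseteq E$ and $z\subseteq Z'$, some automorphism of $G'$ over $B$ fixes $e$ and moves $z$ into $E$. To see this, choose finite $v\subseteq X'$ and $z_0\subseteq Z'$ with $e\subseteq B*F(v)$ and $v\subseteq E*F(z_0)$. After applying a permutation of $Z'$, assume $z\cap z_0=\emptyset$. Since $G'\cong E*F(Z'\setminus z)$ over $E*F(z_0)$, the set $v\cup z$ is primitive. So some automorphism over $B$ fixes $v$ and sends $z$ into $(X'\cap E)\setminus v$.

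Now let $y\subseteq E$ be primitive and let $a\in E$. Choose a primitive $y'\supseteq y$ in $G'$ that generates $a$ over $B$. By the preceding paragraph, an automorphism over $B$ fixes $y$ and $a$ and moves $y'$ into $E$. Iterating through a countable generating set produces a basis of $E$ over $B$. Hence $A$ is free, and Theorem E follows. ∎
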